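\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\gT}{\overline{\langle T\rangle}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[The centralizer of a generic transformation]{The centralizer of a generic measure preserving transformation contains $L^0$ and every Bernoulli shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solecki proved that the closed group generated by a generic measure preserving transformation $T$, which is also the centralizer of $T$, is not isomorphic to the group $L^0(\mu,\T)$ of measurable circle valued functions. We show that it contains a closed copy of $L^0(\mu,\T)$. This determines its closed subgroups up to isomorphism: they are exactly the abelian closed subgroups of the unitary group. We also show that it contains a Bernoulli action of every countably infinite abelian group, with any prescribed entropy in $(0,\infty]$. Thus, although a generic $T$ is rigid, has rank one and has singular spectrum, every Bernoulli shift is isomorphic to a weak limit of powers of $T$. As a corollary, a generic $T$ commutes with Bernoulli flows and is a limit of Bernoulli shifts that commute with it.
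\end{abstract}

\maketitle

\section{Introduction}

The basic fact about the symmetries of a generic $T\in\Aut(X,\mu)$ goes back to Chacon--Schwartzbauer \cite{CS}. Here $\Aut(X,\mu)$ is the Polish group of measure preserving transformations of a standard non-atomic probability space. The centralizer of a generic $T$ is equal to
\[
\gT=\text{the weak closure of }\{T^n \ : \ n\in\Z\}.
\]
King \cite{K1} extended this to all transformations of rank one.

A long series of papers has shown that this abelian group is large. King \cite{K2} found roots of $T$ of all orders in it. De la Rue--de Sam Lazaro \cite{RS} found a flow through $T$, and Tikhonov \cite{T} treated flows with multidimensional time. Ageev \cite{A1,A2} showed that it contains every finite abelian group, and then every countable abelian group as an abstract subgroup; see also Melleray \cite{M}. Stepin--Eremenko \cite{SE} showed that it contains every compact metrizable abelian group. Solecki \cite{S1} proved that it is a continuous homomorphic image of a closed linear subspace of $L^0(\mu,\mathbb{R})$ and contains a dense increasing union of tori. Melleray--Tsankov \cite{MT} proved that it is extremely amenable.

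Glasner and Weiss asked whether $\gT$ is generically isomorphic to $L^0(\mu,\T)$; see \cite{GW} and \cite[Question 1.3]{MT}. To approach this question, Etedadialiabadi \cite{E} characterized the unitary representations of $L^0(\mu,\T)$ whose generic operators satisfy the spectral orthogonality conditions of del Junco--Lema\'nczyk \cite{DL}. Solecki \cite{S2} then gave a negative answer: for a generic $T$, the group $\gT$ is not contained in the image of any continuous homomorphism from $L^0(\mu,\T)$ to $\Aut(X,\mu)$.

So there remain the questions of which topological groups, and which dynamical systems, occur among the symmetries of a generic transformation. In this paper we answer the first question completely, and we give an answer to the second for Bernoulli systems. We show that there is a single comeager set of transformations $T$ with both of the following properties.
\begin{enumerate}
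\item[(A)] \emph{The group $\gT$ has a closed subgroup isomorphic to $L^0(\mu,\T)$. Consequently, a Polish group is isomorphic to a closed subgroup of $\gT$ if and only if it is abelian and isomorphic to a closed subgroup of the unitary group of a separable Hilbert space} (Theorem \ref{TA}).
\item[(B)] \emph{For every countably infinite abelian group $G$ and every $t\in(0,\infty]$, there is a homomorphism $G\to\gT$ which, as an action on $(X,\mu)$, is isomorphic to the Bernoulli action of $G$ with entropy $t$} (Theorem \ref{TB}).
\end{enumerate}

By (A), the isomorphism suggested by Glasner and Weiss holds up to mutual embedding: each of $\gT$ and $L^0(\mu,\T)$ is isomorphic to a closed subgroup of the other. Every abelian closed subgroup of $\Aut(X,\mu)$ is isomorphic to a closed subgroup of the centralizer of a generic transformation. The same is true of every second countable locally compact abelian group and of the additive group of a separable Hilbert space. We also show that the copy of $L^0(\mu,\T)$ in (A) can never act ergodically (Proposition \ref{Perg}).

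For $G=\Z$, statement (B) says that a generic transformation is isomorphic to an automorphism of the $(\frac12,\frac12)$ Bernoulli shift, and that this shift is a weak limit of powers of the automorphism. Such elements cannot be found by a category argument inside $\gT$, since a generic element of $\gT$ is rigid and has zero entropy \cite[Lemma 3]{S1}. We know of two related examples. The centralizer of a Gaussian--Kronecker transformation is a copy of $L^0(\mu,\T)$ \cite{LPT} and contains Bernoulli shifts of infinite entropy, but these transformations form a meager set. Rudolph constructed a rank one action of $\Z^2$ with a direction of positive entropy; see \cite{RSa}. We are not aware of an earlier example of a rank one \emph{transformation} commuting with a transformation of positive entropy.

Both results come from a game in which two players build an increasing sequence of finite abelian groups, together with a transversal of each group in the next one. The outcome is a $(C,F)$-action without spacers in the sense of \cite{D}. We show that, for a generic $T$, the second player can force this action to lie inside $\gT$. We then give the first player strategies that put $L^0(\mu,\T)$, or a Bernoulli action, into the closure of the outcome. Games of this kind are a standard tool for generic structures \cite{KK}. The strategy for (B) uses the idea, familiar from Ornstein theory and from Shields \cite{Sh}, of cutting a process into long independent blocks. The random partitions of $G$ that it needs are obtained by the minimum rule of Broder \cite{B}.

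In Section 3, we prove the theorem about the game. In Section 4, we prove (A). In Sections 5 and 6, we prove (B). In Section 7, we combine (B) with \cite{S1} to obtain Bernoulli flows in $\gT$ and the density of Bernoulli shifts in $\gT$.

\section{Preliminaries}

We take $X=[0,1)$ with Lebesgue measure $\mu$, and we write $\Aut(\mu)$ for $\Aut(X,\mu)$ with the weak topology. Thus $S_k\to S$ if and only if $\mu(\xi\circ S_k\neq\xi\circ S)\to0$ for every measurable function $\xi$ with finitely many values. It suffices to test this on functions $\xi$ whose partitions form an increasing generating sequence. A property is \textbf{generic} if it holds on a comeager set. We use two standard facts about Polish groups: a Polish subgroup is closed, and a topological isomorphism between dense subgroups extends to the whole groups.

Abelian groups are written additively. In particular $\T=\mathbb{R}/\Z$, and $|\theta|\in[0,\frac12]$ is the distance from $\theta\in\T$ to $0$. The topology of convergence in measure on $L^0(\mu,\T)$ is given by the norm
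\[
|f|=\int|f(x)|\,d\mu(x).
\]

\begin{defn}
Let $\Gamma$ be a finite abelian group. A \textbf{step} over $\Gamma$ is a pair $(\Delta,\varphi)$, where $\Delta$ is a finite abelian group containing $\Gamma$ and $\varphi:\Delta\to\Gamma$ is a map such that
\[
\varphi(\delta+\gamma)=\varphi(\delta)+\gamma\qquad(\delta\in\Delta,\ \gamma\in\Gamma).
\]
\end{defn}

The map $\varphi$ need not be a homomorphism. It sends the uniform measure on $\Delta$ to the uniform measure on $\Gamma$. If $(\Delta',\varphi')$ is a step over $\Delta$, then $(\Delta',\varphi\varphi')$ is a step over $\Gamma$.

\begin{defn}
A \textbf{chain} is a sequence $\{0\}=\Gamma_0\subseteq\Gamma_1\subseteq\cdots$ with maps $\varphi_j$ such that $(\Gamma_{j+1},\varphi_j)$ is a step over $\Gamma_j$ for every $j$. Its \textbf{space} is
\[
\Omega=\Big\{\omega\in\prod_j\Gamma_j \ : \ \varphi_j(\omega_{j+1})=\omega_j\text{ for all }j\Big\},
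\]
with the probability measure $\nu$ under which every $\omega_j$ is uniform. Its \textbf{group} is $\Lambda=\bigcup_j\Gamma_j$. An element $\gamma\in\Gamma_j$ acts on $\Omega$ by $(\gamma\omega)_i=\omega_i+\gamma$ for $i\geq j$, which also determines the coordinates with $i<j$. In this way $\Lambda$ is a subgroup of $\Aut(\Omega,\nu)$.
\end{defn}

Now let $G$ be a countably infinite abelian group. Suppose that $G_0=\Z^r\oplus A$ is a finitely generated subgroup, with $A$ finite and $r\geq0$. We call $B=\{0,\dots,N-1\}^r\times A$ a \textbf{box} in $G_0$. The quotient map $G_0\to G_0/(N\Z)^r$ is a bijection on $B$, so $G$ can be partitioned into translates of $B$. The group $G$ has a F{\o}lner sequence consisting of boxes, and their sizes tend to infinity.

For a finite set $\Gamma$, a \textbf{$\Gamma$-field} is a random function $x:G\to\Gamma$ whose law is invariant under translations of $G$. We denote its entropy per site by $h(x)$, and Shannon entropy by $\Ent$. Entropy does not increase under factor maps, is subadditive, and is additive for independent fields. We also use the following facts.
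\begin{enumerate}
\item[(E1)] If $B$ is a box or a single point, then $h(x)\leq\Ent(x|_B)/|B|$.
\item[(E2)] (Fano's inequality.) If $x,y$ are jointly stationary $\Gamma$-fields and $\PP(x(0)\neq y(0))\leq p\leq\frac12$, then
\[
|h(x)-h(y)|\leq\Ent(p,1-p)+p\log|\Gamma|.
\]
\item[(E3)] (Shannon--McMillan theorem, Kieffer \cite{Ki}.) Let $x$ be ergodic and $\alpha>0$. For every set $B$ far enough in a F{\o}lner sequence, $x|_B$ lies with probability at least $1-\alpha$ in a fixed set of at most $e^{(h(x)+\alpha)|B|}$ configurations.
\end{enumerate}

A \textbf{Bernoulli action} of $G$ is the shift on $(Y,\lambda)^G$, where $(Y,\lambda)$ is a non-trivial standard probability space. The following theorem is proved in \cite{OW}; for $G=\Z$ it is due to Ornstein \cite{O}.

\begin{thm}[Ornstein--Weiss]\label{TOW}
Let $G$ be a countably infinite amenable group. Every free action of $G$ that is a factor of a Bernoulli action is isomorphic to a Bernoulli action. Bernoulli actions of $G$ with the same entropy, finite or infinite, are isomorphic.
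\end{thm}

\section{Generic behavior of the powers of a transformation}

In this section, we isolate the only property of a generic transformation that is used in the proofs of (A) and (B).

\begin{defn}
Let $T\in\Aut(\mu)$. Two players build a chain. In round $k=0,1,\dots$, player I chooses a step $(\Gamma_{2k+1},\varphi_{2k})$ over $\Gamma_{2k}$. Then player II chooses a step $(\Gamma_{2k+2},\varphi_{2k+1})$ over $\Gamma_{2k+1}$. Player II wins if there is an isomorphism of $(\Omega,\nu)$ with $(X,\mu)$ that carries $\Lambda$ into $\gT$. We say that $T$ is \textbf{absorbing} if player II has a winning strategy.
\end{defn}

\begin{thm}\label{Tgame}
A generic $T\in\Aut(\mu)$ is absorbing.
\end{thm}

The proof rests on an extension property for finite groups that are approximated by powers of $T$.

\begin{defn}
A \textbf{frame} is a triple $\mathcal{F}=(\Gamma,\xi,n)$, where $\Gamma$ is a finite abelian group, $\xi:X\to\Gamma$ is measurable, and $n:\Gamma\to\Z$ is an arbitrary map. Its \textbf{defect} with respect to $T$ is
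\[
e_T(\mathcal{F})=\max_{\gamma\in\Gamma}\ \mu\big(\xi\circ T^{n(\gamma)}\neq\xi+\gamma\big).
\]
\end{defn}

The defect is a continuous function of $T$. For every $\gamma$, the laws of $\xi$ and $\xi+\gamma$ are within $e_T(\mathcal{F})$ of each other in total variation. Averaging over $\gamma$, we see that the law of $\xi$ is within $e_T(\mathcal{F})$ of the uniform measure.

\begin{prop}\label{Pext}
A generic $T\in\Aut(\mu)$ has the following property. Let $\mathcal{F}=(\Gamma,\xi,n)$ be a frame, $(\Delta,\varphi)$ a step over $\Gamma$, $B\subseteq X$ a Borel set, and $\epsilon>0$. Then there are a step $(\Delta',\varphi')$ over $\Delta$ and a frame $\mathcal{F}'=(\Delta',\xi',n')$ such that
\begin{enumerate}
\item $e_T(\mathcal{F}')<\epsilon$,
\item $\mu(\varphi\varphi'\xi'\neq\xi)<e_T(\mathcal{F})+\epsilon$,
\item $\mu(B\mathbin{\triangle}B')<\epsilon$ for some $\xi'$-measurable set $B'$.
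\end{enumerate}
\end{prop}

\begin{proof}
Changing $\xi$ on a set of measure $\alpha$ changes the defect by at most $2\alpha$. So it is enough to consider rational $\epsilon$, and $\xi$ and $B$ that are measurable with respect to a finite dyadic partition. Up to isomorphism, there are countably many such data. Fix them. The set of $T$ for which $(\Delta',\varphi')$ and $\mathcal{F}'$ exist is open, and we show that it is dense.

Let $W$ be a non-empty basic open set, defined by conditions on the images of finitely many dyadic intervals. By the weak approximation theorem of Halmos \cite{H}, $W$ contains a cyclic permutation $T_0$ of the $N$ dyadic intervals of some rank. We may take the rank so high that $\xi$, $B$ and the intervals defining $W$ are measurable with respect to these $N$ intervals. Label them by a map $\kappa:X\to\Z/N\Z$ with $\kappa\circ T_0=\kappa+1$, and write $\xi=\bar\xi\circ\kappa$. For every $T$ and $j\in\Z$ we have
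\[
\mu(\kappa\circ T^j\neq\kappa+j)\leq|j|\,\mu(\kappa\circ T\neq\kappa+1).
\]
Hence there is $\alpha>0$ such that
\begin{equation}\label{near}
\mu(\kappa\circ T\neq\kappa+1)<\alpha\quad\Longrightarrow\quad T\in W\ \text{ and }\ e_{T_0}(\mathcal{F})<e_T(\mathcal{F})+\epsilon.
\end{equation}

Put $\Delta'=\Delta\oplus\Z/N\Z$. Define $\varphi':\Delta'\to\Delta$ and $p:\Delta'\to\Z/N\Z$ by
\[
\varphi'(\delta,i)=\delta+\bar\xi(i),\qquad p(\delta,i)=i+n(\varphi(\delta)).
\]
Then $(\Delta',\varphi')$ is a step over $\Delta$. The map $p$ preserves uniform measures, and $p(\delta'+s_0)=p(\delta')+1$ for $s_0=(0,1)\in\Delta'$.

Embed $\Delta'$ in a torus $\T^r$. A Borel transversal for the cosets of $\Delta'$ gives a Borel map $\xi':\T^r\to\Delta'$ such that $\xi'(y+\delta')=\xi'(y)+\delta'$. This map is uniformly distributed for Haar measure. So $p\circ\xi'$ and $\kappa$ have the same law, and we can identify the measure spaces $\T^r$ and $X$ in such a way that
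\[
\kappa=p\circ\xi'.
\]
In particular $B$ is $\xi'$-measurable, which gives (3).

Let $T$ be the rotation of $\T^r$ by a topological generator $s$. Translations act continuously on $L^1(\T^r)$. If $s$ is close enough to $s_0$, then $\mu(\xi'\circ T\neq\xi'+s_0)<\alpha$, and so (\ref{near}) applies. For each $\delta'\in\Delta'$, choose an integer $n'(\delta')$ with $n'(\delta')s$ so close to $\delta'$ that (1) holds.

Finally, write $\xi'=(\delta,i)$. Then
\[
\varphi\varphi'\xi'=\bar\xi(i)+\varphi(\delta),\qquad \xi=\bar\xi\big(i+n(\varphi(\delta))\big).
\]
Since $\varphi(\delta)$ and $i$ are independent and uniform,
\[
\mu(\varphi\varphi'\xi'\neq\xi)=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\mu\big(\xi\circ T_0^{n(\gamma)}\neq\xi+\gamma\big)\leq e_{T_0}(\mathcal{F}).
\]
Together with (\ref{near}), this gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tgame}]
Let $T$ be as in Proposition \ref{Pext}. Let $(B_k)$ list the finite unions of dyadic intervals, each infinitely often. Player II keeps frames $\mathcal{F}_k=(\Gamma_{2k},\xi_k,n_k)$ with $e_T(\mathcal{F}_k)<2^{-k}$, starting with a frame on the trivial group. In round $k$, player II applies the proposition to $\mathcal{F}_k$, the step chosen by player I, the set $B_k$, and $\epsilon=2^{-k-1}$. This gives the next move and the next frame, and
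\[
\mu(\varphi_{2k}\varphi_{2k+1}\xi_{k+1}\neq\xi_k)<2^{1-k}.
\]
By the Borel--Cantelli lemma, for almost every $x$ there is a unique $\omega(x)\in\Omega$ with $\omega_{2k}(x)=\xi_k(x)$ for all large $k$. Moreover,
\begin{equation}\label{close}
\mu(\omega_{2k}\neq\xi_k)\leq2^{2-k}.
\end{equation}

The law of $\omega_{2k}$ is therefore within $5\cdot2^{-k}$ of the uniform measure. Projecting to a fixed coordinate and letting $k\to\infty$, we see that $\omega$ sends $\mu$ to $\nu$. By (3) and (\ref{close}), every $B_k$ is $\omega$-measurable modulo null sets. Hence $\omega$ is an isomorphism of measure spaces, and we use it to identify $X$ with $\Omega$. If $\gamma\in\Gamma_{2k}$, then
\[
\mu\big(\omega_{2k}\circ T^{n_k(\gamma)}\neq\omega_{2k}+\gamma\big)\leq9\cdot2^{-k}.
\]
Thus $T^{n_k(\gamma)}\to\gamma$ for every $\gamma\in\Lambda$, and player II wins.
\end{proof}

Since $\gT$ is closed, it remains to see what player I can force into the closure of $\Lambda$ in $\Aut(\Omega,\nu)$.

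\section{Closed subgroups}

Let $\mathcal{U}(H)$ be the unitary group of a separable infinite dimensional Hilbert space, with the strong topology.

\begin{thm}\label{TA}
Let $T$ be absorbing. Then $\gT$ has a closed subgroup isomorphic to $L^0(\mu,\T)$. A Polish group is isomorphic to a closed subgroup of $\gT$ if and only if it is abelian and isomorphic to a closed subgroup of $\mathcal{U}(H)$.
\end{thm}

We first describe the moves of player I. Identify $X$ with $\{0,1\}^{\mathbb{N}}$, and let $L_k\subseteq L^0(\mu,\T)$ be the finite group of functions
\[
\{0,1\}^k\to2^{-k}\Z/\Z.
\]
These groups increase from $L_0=\{0\}$, and their union $L$ is dense. For $z\in\{0,1\}$, define $r_z:L_{k+1}\to L_k$ by
\[
r_z(u)(a)=\lfloor u(az)\rfloor_k\qquad(a\in\{0,1\}^k),
\]
where $\lfloor\cdot\rfloor_k$ denotes rounding down to a multiple of $2^{-k}$. Then $r_z(u+f)=r_z(u)+f$ for $f\in L_k$.

Suppose that $L_k$ has been identified with a subgroup of $\Gamma_{2k}$. Player I chooses
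\begin{equation}\label{move}
\begin{split}
\Gamma_{2k+1}&=\Big((\Gamma_{2k}\oplus L_{k+1})\big/\{(f,-f) \ : \ f\in L_k\}\Big)\oplus\Z/2\Z,\\
\varphi_{2k}([\gamma,u],z)&=\gamma+r_z(u).
\end{split}
\end{equation}
The map $\varphi_{2k}$ is well defined. Both $\Gamma_{2k}$ and $L_{k+1}$ embed in $\Gamma_{2k+1}$, and the two embeddings agree on $L_k$. So (\ref{move}) is a step, and after any answer of player II we have $L_{k+1}\subseteq\Gamma_{2k+2}$. At the end of the game, $L\subseteq\Lambda$.

\begin{lem}\label{Lnorm}
If player I uses the moves (\ref{move}), then for all $f\in L$ and $k\geq1$,
\[
2|f|\leq\nu\big((f\omega)_{2k}\neq\omega_{2k}\big)\leq4^k|f|.
\]
\end{lem}

\begin{proof}
Put $I_j(\omega)=(f\omega)_j-\omega_j\in\Gamma_j$. We show by downward induction on $k\geq1$ that
\begin{equation}\label{mart}
I_{2k}\in L_k\qquad\text{and}\qquad\int|I_{2k}|\,d\nu=|f|.
\end{equation}
This holds for all large $k$, because then $I_{2k}=f$. Assume it for $k+1$.

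The values of $I_{2k+2}$ lie in $L_{k+1}\subseteq\Gamma_{2k+1}$, and $\varphi_{2k+1}$ commutes with translations by $\Gamma_{2k+1}$. Hence $I_{2k+1}=I_{2k+2}$. Writing $\omega_{2k+1}=([\gamma,u],z)$, we obtain
\[
I_{2k}=r_z(u+I_{2k+2})-r_z(u)\in L_k.
\]
Since $\Lambda$ is abelian, the function $I_{2k+2}$ is invariant under the action of $\Gamma_{2k+1}$ on $\Omega$. Therefore $\omega_{2k+1}$ is uniform and independent of $I_{2k+2}$.

Condition on $I_{2k+2}$ and $z$. Fix $a\in\{0,1\}^k$ and put $\theta=I_{2k+2}(az)$. Modulo $2^{-k}$, the value $u(az)$ is $0$ or $2^{-k-1}$, with equal probabilities. If $\theta\in2^{-k}\Z/\Z$, then $I_{2k}(a)=\theta$. Otherwise $I_{2k}(a)=\theta\pm2^{-k-1}$, with equal probabilities. As $k\geq1$, the function $|\cdot|$ on $\T$ is affine between consecutive multiples of $2^{-k}$. So in both cases the conditional expectation of $|I_{2k}(a)|$ is $|\theta|$. Averaging over $a$ and $z$ proves (\ref{mart}).

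Every non-zero element of $L_k$ has norm between $4^{-k}$ and $\frac12$. The lemma now follows from (\ref{mart}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{TA}]
Play the moves (\ref{move}) against a winning strategy of player II. By Lemma \ref{Lnorm}, the topologies induced on $L$ by $L^0(\mu,\T)$ and by $\Aut(\Omega,\nu)$ coincide. Hence the closure of $L$ in $\Aut(\Omega,\nu)$ is isomorphic to $L^0(\mu,\T)$. The winning isomorphism carries this closure into $\gT$.

An abelian closed subgroup of $\mathcal{U}(H)$ generates an abelian von Neumann algebra. This algebra is isomorphic to $L^\infty(\lambda)$ for a standard probability measure $\lambda$, and its unitary group with the strong topology is $L^0(\lambda,\T)$. The latter embeds in $L^0(\lambda\times\mu,\T)\cong L^0(\mu,\T)$. So the given group embeds in $\gT$, and its image is closed since it is Polish. Conversely, $\gT$ is abelian, and the Koopman representation embeds it in $\mathcal{U}(H)$ as a closed subgroup.
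\end{proof}

The next proposition shows that Theorem \ref{TA} cannot be strengthened to give an ergodic copy of $L^0(\mu,\T)$. It follows the idea of Solecki \cite{S2} that ergodic actions of this group create convolutions in the spectrum. Let $\sigma_T$ be the maximal spectral type of $T$ on the functions of mean zero. For a generic $T$ we have $\sigma_T\ast\sigma_T\perp\sigma_T$; see \cite{DL}.

\begin{prop}\label{Perg}
If $\sigma_T\ast\sigma_T\perp\sigma_T$, then no continuous homomorphism from $L^0(\mu,\T)$ to the centralizer of $T$ defines an ergodic action.
\end{prop}

\begin{proof}
Suppose there is such an action. For $A\subseteq X$, let $E_A$ be the conditional expectation onto the sets fixed by all elements of $L^0(\mu,\T)$ that vanish off $A$. These projections commute with $T$ and satisfy $E_AE_{A'}=E_{A\cup A'}$. By ergodicity, $E_X$ is the projection onto the constants.

Fix a unit vector $v\in L^2$ of mean zero. The vector $E_Av$ lies in the closed convex hull of the orbit of $v$ under the elements vanishing off $A$. By continuity, there is $m$ such that $\|E_Av\|\geq\frac12$ whenever $\mu(A)\leq1/m$. Choose $k$ with $(1-1/m)^k<\frac14$, and split $X$ into sets $A_1,\dots,A_{mk}$ of equal measure. Then $v$ is the orthogonal sum of the vectors
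\[
v_S=\prod_{i\in S}(1-E_{A_i})\prod_{i\notin S}E_{A_i}\,v\qquad(S\subseteq\{1,\dots,mk\}).
\]
Suppose that $v_S=0$ whenever $|S|\leq k$. A random $k$-element set misses a given $S$ with $|S|>k$ with probability at most $(1-1/m)^k$. So the average of $\|E_Av\|^2$ over all unions $A$ of $k$ of the sets $A_i$ is less than $\frac14$, which is impossible.

Hence $v_S\neq0$ for some $S$ with $|S|\leq k$. Put $A=\bigcup_{i\in S}A_i$. The functions $E_Av$ and $v_S=E_{X\setminus A}v_S$ are non-zero and have mean zero. They are measurable with respect to two $T$-invariant $\sigma$-algebras, which are independent because $E_AE_{X\setminus A}=E_X$. The spectral measure of their product is thus the convolution of their spectral measures. It is non-zero and absolutely continuous with respect to both $\sigma_T$ and $\sigma_T\ast\sigma_T$, a contradiction.
\end{proof}

\section{Bernoulli actions}

Throughout this section and the next one, $G$ is a countably infinite abelian group.

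\begin{thm}\label{TB}
Let $T$ be absorbing and let $t\in(0,\infty]$. Then there is a homomorphism $G\to\gT$ which, as an action of $G$ on $(X,\mu)$, is isomorphic to the Bernoulli action with entropy $t$.
\end{thm}

We will construct the orbit of a random point of $\Omega$ as a limit of fields with values in the groups $\Gamma_{2k}$. In this section, we prove the proposition that leads from one field to the next.

Fix a probability space carrying independent random variables, uniform on $[0,1]$ and indexed by $\mathbb{N}\times G$. Shifting the second index is a Bernoulli action of $G$. The variables with a given first index form a \textbf{layer}. A layer is called new if it has not been used earlier in the construction.

\begin{defn}
Let $\Gamma$ be a finite abelian group. A $\Gamma$-field $x$ is \textbf{good} if the following hold.
\begin{enumerate}
\item It is an equivariant measurable function of finitely many layers.
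\item It is \textbf{symmetric}: $x+\gamma$ has the same law as $x$ for every $\gamma\in\Gamma$.
\item It is \textbf{finitely dependent}: there is a finite set $R\subseteq G$, with $0\in R=-R$, such that $x|_A$ and $x|_{A'}$ are independent whenever $(A+R)\cap A'=\emptyset$.
\end{enumerate}
\end{defn}

A good field is ergodic. We call sets $A_i$ \textbf{$R$-separated} if $(A_i+R)\cap A_j=\emptyset$ for $i\neq j$. By (3), the restrictions of $x$ to $R$-separated sets are mutually independent.

\begin{prop}\label{Pmain}
Let $x$ be a good $\Gamma$-field, $E\subseteq G$ a finite set, and $\epsilon>0$. Then there are a step $(\Delta,\varphi)$ over $\Gamma$ and elements $\pi(g)\in\Delta$ for $g\in E$, with $\pi(g)\neq0$ for $g\neq0$, that have the following property. For every step $(\Delta',\varphi')$ over $\Delta$, there is a good $\Delta'$-field $x'$ such that
\begin{enumerate}
\item[(a)] $\PP\big(\varphi\varphi'(x'(0))\neq x(0)\big)<\epsilon$,
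\item[(b)] $\PP\big(x'(g)\neq x'(0)+\pi(g)\big)<\epsilon$ for all $g\in E$,
\item[(c)] $|h(x')-h(x)|<\epsilon$.
\end{enumerate}
\end{prop}

Thus $x'$ nearly lifts $x$ and has nearly the same entropy, while along $E$ it is nearly deterministic. The order of the quantifiers matters: the step $(\Delta',\varphi')$ will be chosen by player II, and we have no control over its size.

For the proof we need slowly varying fields. Let $F\subseteq G$ be finite and non-empty, and let $D$ be a finite abelian group. Using new layers, take independent variables $V_g$ uniform on $[0,1]$ and $U_g$ uniform on $D$, for $g\in G$. Define
\begin{equation}\label{anchor}
c(g)=\text{the point of }g+F\text{ at which }V\text{ is least},\qquad d(g)=U_{c(g)}.
\end{equation}
We call $c(g)$ the \textbf{anchor} of $g$. The field $d$ is good, since $d(g)$ depends only on the variables indexed by $g+F$, and adding a constant to all $U_g$ adds it to $d$.

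\begin{lem}\label{Lslow}
Given $D$, a finite non-empty set $W\subseteq G$ and $\alpha>0$, one can choose $F$ so that
\[
\PP(c\text{ is not constant on }W)<\alpha\qquad\text{and}\qquad h(d)<\alpha.
\]
\end{lem}

\begin{proof}
The map $c$ is constant on $W$ if the minimum of $V$ over $W+F$ is attained in $\bigcap_{g\in W}(g+F)$. The probability of this event is the ratio of the sizes of these two sets, and it tends to $1$ as $F$ runs through a F{\o}lner sequence.

Let $B$ be a box, and let $p$ be the probability that $c$ is not constant on $B$. By (E1),
\[
h(d)\leq\frac{\log2+\log|D|}{|B|}+p\log|D|.
\]
Choose first $B$ large, and then $F$ far enough in a F{\o}lner sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmain}]
Let $\alpha\in(0,\frac1{10})$ be small in terms of $\epsilon$ and $|\Gamma|$. Let $R$ witness the finite dependence of $x$, and enlarge it to contain $E$.

\smallskip
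\noindent\emph{The step.} Choose a box $B=\{0,\dots,N-1\}^r\times A$, in a subgroup $G_0$ containing $R$, such that the conclusion of (E3) holds and the set
\[
\partial B=\{b\in B \ : \ b+R\not\subseteq B\}
\]
has fewer than $\alpha|B|$ elements. We also require that $|B|\geq2$ and
\begin{equation}\label{large}
e^{-\alpha|B|}<\alpha,\qquad \Ent\Big(\frac1{|B|},1-\frac1{|B|}\Big)+\frac{\log2}{|B|}<\alpha.
\end{equation}
Let $Z$ be a cyclic group of order $\lceil e^{(h(x)+2\alpha)|B|}\rceil$. To each configuration given by (E3), of probability $q$ say, assign $\lfloor q|Z|\rfloor$ elements of $Z$, with no element used twice. Assign the remaining elements of $Z$ arbitrarily. This defines configurations $w_z\in\Gamma^B$ for $z\in Z$. For uniform $z$, the law of $w_z$ is within $\alpha+e^{-\alpha|B|}<2\alpha$ of the law of $x|_B$ in total variation.

Let $M=G_0/(N\Z)^r$, and let $\pi:G_0\to M$ be the quotient map, which is a bijection on $B$. Put
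\[
\Delta=\Gamma\oplus M\oplus Z,\qquad \varphi(\gamma,\pi(b),z)=\gamma+w_z(b)\quad(b\in B).
\]
This is a step over $\Gamma$. If $0\neq g\in E$ and $b\in B\setminus\partial B$, then $b$ and $b+g$ are distinct points of $B$. Hence $\pi(g)\neq0$.

\smallskip
\noindent\emph{Coupling on one box.} We claim that for every $\delta\in\Delta$ there is a set $B_\delta\subseteq B\setminus\partial B$, with $|B\setminus B_\delta|\leq2\alpha|B|$, such that for uniform $z\in Z$ the law of
\begin{equation}\label{read}
\big(\varphi(\delta+\pi(b)+z)\big)_{b\in B_\delta}
\end{equation}
is within $2\alpha$ of the law of $x|_{B_\delta}$.

Write $\delta=(\gamma,m,z_0)$. Let $\tau$ be the permutation of $B$ defined by $\pi(\tau b)=\pi(b)+m$, and put
\[
B_\delta=\{b\in B \ : \ b\notin\partial B\text{ and }\tau b\notin\partial B\}.
\]
The entries of (\ref{read}) are $\gamma+w_{z_0+z}(\tau b)$. Since $x$ is symmetric, the law of (\ref{read}) is within $2\alpha$ of the law of $(x(\tau b))_{b\in B_\delta}$.

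Split $B$ into pieces according to the value of $\tau b-b$. If $b\in B_\delta$ and $g\in R$, then $b+g$ and $\tau b+g$ both lie in $B$, so $\tau(b+g)=\tau b+g$. Thus $b+R$ lies in the piece containing $b$, and $\tau b+R$ lies in the image of that piece. It follows that the intersections of the pieces with $B_\delta$ are $R$-separated, and so are their images under $\tau$. On each piece $\tau$ is a translation. By independence and stationarity, $(x(\tau b))_{b\in B_\delta}$ has the same law as $x|_{B_\delta}$. This proves the claim.

By the claim, there is a measurable function $\zeta_\delta:\Gamma^{B_\delta}\times[0,1]\to Z$ with the following property. If $Y$ is uniform on $[0,1]$ and independent of $x$, then $z=\zeta_\delta(x|_{B_\delta},Y)$ is uniform on $Z$, and
\begin{equation}\label{couple}
\PP\big(\varphi(\delta+\pi(b)+z)=x(b)\text{ for all }b\in B_\delta\big)\geq1-2\alpha.
\end{equation}

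\smallskip
\noindent\emph{The field $x'$.} Now let $(\Delta',\varphi')$ be any step over $\Delta$. Apply Lemma \ref{Lslow} with $D=\Delta'$ and $W=B-B$ to get $c$ and $d$. They are independent of $x$. Fix $\Sigma\subseteq G$ such that the sets $\sigma+B$, $\sigma\in\Sigma$, partition $G$. Define a random set
\[
C=\{a\in G \ : \ c\text{ is constant on }a+B\text{ and }a-c(a)\in\Sigma\}.
\]
The sets $a+B$, $a\in C$, are pairwise disjoint: two of them that meet have the same anchor, so they belong to the same translate of the fixed partition. They cover every $g$ such that $c$ is constant on $g+B-B$. Indeed, if $g-c(g)=\sigma+b$ with $\sigma\in\Sigma$ and $b\in B$, then $g-b\in C$. By stationarity,
\begin{equation}\label{cover}
\PP(0\in C+B)>1-\alpha,\qquad \PP(0\in C)\leq\frac1{|B|}.
\end{equation}

Let $(Y_g)_{g\in G}$ be a new layer. For $a\in C$, put $\delta_a=\varphi'(d(a))\in\Delta$ and
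\[
z_a=\zeta_{\delta_a}\Big(\big(x(a+b)\big)_{b\in B_{\delta_a}},Y_a\Big).
\]
Define
\[
x'(g)=
\begin{cases}
d(g)+\pi(b)+z_a&\text{if }g=a+b\text{ with }a\in C,\ b\in B,\\
d(g)&\text{if }g\notin C+B.
\end{cases}
\]
This is an equivariant function of finitely many layers.

Condition on the variables $V$ and $U$ of (\ref{anchor}). The sets $a+B_{\delta_a}$, $a\in C$, are then fixed, and they are $R$-separated because $B_\delta+R\subseteq B$. So the $z_a$ are conditionally independent and uniform on $Z$. Therefore the law of $x'$ is unchanged if the $z_a$ are taken from a family of independent uniform variables, indexed by $G$ and independent of $V$ and $U$. In that description, $x'(g)$ depends only on the variables indexed by a fixed finite set translated by $g$. Moreover, adding a constant to all $U_g$ adds it to $x'$. Hence $x'$ is finitely dependent and symmetric, and so it is good.

\smallskip
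\noindent\emph{The estimates.} Let $a\in C$ and $b\in B$. Since $d$ is constant on $a+B$ and $\pi(b)+z_a\in\Delta$, we have
\[
\varphi\varphi'(x'(a+b))=\varphi(\delta_a+\pi(b)+z_a).
\]
By (\ref{couple}), given $V$ and $U$, the expected number of points of $a+B$ at which $\varphi\varphi'x'$ differs from $x$ is at most $4\alpha|B|$. By (\ref{cover}) and stationarity,
\begin{equation}\label{esta}
\PP\big(\varphi\varphi'(x'(0))\neq x(0)\big)\leq\alpha+4\alpha=5\alpha.
\end{equation}

If $0=a+b$ with $a\in C$ and $b\in B\setminus\partial B$, then every $g\in E$ lies in $a+B$, and $x'(g)=x'(0)+\pi(g)$. So the probability in (b) is at most $\alpha+|\partial B|/|B|<2\alpha$.

Let $v$ be the field equal to $z_a$ at $a\in C$ and to an extra symbol off $C$. By (E1), (\ref{large}) and (\ref{cover}),
\[
h(v)\leq\Ent\Big(\frac1{|B|},1-\frac1{|B|}\Big)+\frac{\log|Z|}{|B|}\leq h(x)+3\alpha.
\]
The field $x'$ is a factor of the pair $(d,v)$, so $h(x')\leq h(x)+4\alpha$. On the other hand, (\ref{esta}) and (E2) give
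\[
h(x')\geq h(\varphi\varphi'x')\geq h(x)-\Ent(5\alpha,1-5\alpha)-5\alpha\log|\Gamma|.
\]
Thus (a), (b) and (c) hold if $\alpha$ is small enough.
\end{proof}

\section{Proof of Theorem \ref{TB}}

Choose real numbers $0<t_1<t_2<\cdots$ tending to $t$, and finite sets $E_0\subseteq E_1\subseteq\cdots$ with union $G$. We play as player I against a winning strategy of player II. Along the way we construct good $\Gamma_{2k}$-fields $x_k$ with $h(x_k)<t_{k+1}$, starting with $x_0=0$.

Suppose that $\Gamma_{2k}$ and $x_k$ are given, and put
\[
\epsilon_k=\min\Big\{\frac{2^{-k}}{1+\log|\Gamma_{2k}|},\ t_{k+2}-t_{k+1}\Big\}.
\]
We first adjust the entropy. Choose a finite abelian group $D$ with $\log|D|>t_{k+1}$. On new layers, take a $D$-field $u$ with independent entries and entropy $t_{k+1}-h(x_k)$, and a $D$-field $d$ as in Lemma \ref{Lslow} with $h(d)<\epsilon_k/2$. Then
\[
\tilde x=(x_k,\,u+d)
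\]
is a good $(\Gamma_{2k}\oplus D)$-field. Since $|h(u+d)-h(u)|\leq h(d)$, we have $|h(\tilde x)-t_{k+1}|<\epsilon_k/2$.

Apply Proposition \ref{Pmain} to $\tilde x$, $E_k$ and $\epsilon_k/2$. It gives a step $(\Delta,\varphi)$ over $\Gamma_{2k}\oplus D$ and elements $\pi_k(g)\in\Delta$ for $g\in E_k$. Player I plays $\Gamma_{2k+1}=\Delta$, with $\varphi_{2k}$ equal to $\varphi$ followed by the projection onto $\Gamma_{2k}$. Player II answers with $(\Gamma_{2k+2},\varphi_{2k+1})$. The proposition now provides a good $\Gamma_{2k+2}$-field $x_{k+1}$ such that
\begin{gather}
\PP\big(\varphi_{2k}\varphi_{2k+1}(x_{k+1}(0))\neq x_k(0)\big)<\epsilon_k,\label{i1}\\
\PP\big(x_{k+1}(g)\neq x_{k+1}(0)+\pi_k(g)\big)<\epsilon_k\qquad(g\in E_k),\label{i2}\\
|h(x_{k+1})-t_{k+1}|<\epsilon_k.\label{i3}
\end{gather}
In particular $h(x_{k+1})<t_{k+2}$, so the construction continues. Let $(\Omega,\nu)$ and $\Lambda$ be the space and the group of the resulting chain.

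By (\ref{i1}) and the Borel--Cantelli lemma, almost surely for each $g\in G$ there is a unique point $y(g)\in\Omega$ whose $\Gamma_{2k}$-coordinate equals $x_k(g)$ for all large $k$. Denote this coordinate by $y_k(g)$. Then $y$ is an equivariant function of the layers, and
\begin{equation}\label{tail}
\PP\big(y_k(0)\neq x_k(0)\big)\leq\sum_{j\geq k}\epsilon_j\leq\frac{2^{1-k}}{1+\log|\Gamma_{2k}|}.
\end{equation}
Each $x_k(0)$ is uniform, because $x_k$ is symmetric. Projecting to a fixed coordinate and letting $k\to\infty$ in (\ref{tail}), we see that $y(0)$ has law $\nu$. By (\ref{i3}), (\ref{tail}) and (E2),
\begin{equation}\label{ent}
\lim_k h(y_k)=\lim_k h(x_k)=t.
\end{equation}

We next show that $y(0)$ determines the whole field $y$. Fix $g\in G$. By (\ref{i2}) and (\ref{tail}),
\begin{equation}\label{det}
\PP\big(y_{k+1}(g)\neq y_{k+1}(0)+\pi_k(g)\big)\longrightarrow0.
\end{equation}
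So the points $\pi_k(g)y(0)$ converge in probability to $y(g)$ in the compact metrizable space $\Omega$. Hence the maps $\pi_k(g):\Omega\to\Omega$ converge in $\nu$-measure to a map $\rho(g)$, and
\[
y(g)=\rho(g)\,y(0)\qquad\text{almost surely}.
\]
Since $y(g)$ has law $\nu$, the map $\rho(g)$ preserves $\nu$. By stationarity, $y(g+g')=\rho(g)y(g')$ almost surely. Therefore $\rho(g+g')=\rho(g)\rho(g')$ almost everywhere, and $\rho(0)$ is the identity. Thus $\rho$ is a homomorphism $G\to\Aut(\Omega,\nu)$. By (\ref{det}), $\pi_k(g)\to\rho(g)$ in the weak topology, so
\[
\rho(G)\subseteq\overline{\Lambda}.
\]

If $g\neq0$, then $\pi_k(g)\neq0$ for large $k$, and (\ref{det}) shows that $y(g)\neq y(0)$ almost surely. So $\rho$ is free. The random variable $y(0)$ is a factor map from the Bernoulli action on the layers onto $\rho$. The partitions of $\Omega$ by the $\Gamma_{2k}$-coordinates increase and generate, and the fields they define under $\rho$ are the $y_k$. By (\ref{ent}), $\rho$ has entropy $t$.

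Theorem \ref{TOW} now shows that $\rho$ is isomorphic to the Bernoulli action of $G$ with entropy $t$. Since player II wins, some isomorphism of $(\Omega,\nu)$ with $(X,\mu)$ carries $\overline{\Lambda}$, and hence $\rho(G)$, into $\gT$. \qed

\section{Bernoulli flows}

We finish by combining Theorem \ref{TB} for $G=\Z$ with the structure of $\gT$ found by Solecki.

\begin{cor}\label{Cflow}
For a generic $T\in\Aut(\mu)$, the following hold for every $t\in(0,\infty]$.
\begin{enumerate}
\item The group $\gT$ contains a Bernoulli flow whose time one map has entropy $t$.
\item The transformations isomorphic to the Bernoulli shift of entropy $t$ are dense in $\gT$. In particular, $T$ is a limit of such transformations, all commuting with $T$.
\end{enumerate}
\end{cor}

Besides the next theorem \cite{S1}, we need two results of Ornstein \cite{O}. A flow whose time one map is Bernoulli is a Bernoulli flow, and a transformation with a Bernoulli power is Bernoulli.

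\begin{thm}[Solecki]\label{TS}
For a generic $T\in\Aut(\mu)$, the group $\gT$ is the image of a closed linear subspace of $L^0(\mu,\mathbb{R})$ under a continuous homomorphism. It contains an increasing sequence of finite dimensional tori with dense union.
\end{thm}

\begin{proof}[Proof of Corollary \ref{Cflow}]
Let $T$ be absorbing and satisfy the conclusion of Theorem \ref{TS}. By Theorem \ref{TB}, there is $S\in\gT$ isomorphic to the Bernoulli shift of entropy $t$.

Write $S=\Theta(v)$, where $\Theta$ is the homomorphism of Theorem \ref{TS}. Then $s\mapsto\Theta(sv)$ is a continuous one-parameter subgroup of $\gT$ with time one map $S$. This proves (1).

Since the union of the tori is dense, the elements of finite order are dense in $\gT$. Hence so are the products $SQ$ with $Q\in\gT$ of finite order. If $Q^n$ is the identity, with $n\geq1$, then $(SQ)^n=S^n$ is Bernoulli of entropy $nt$. So $SQ$ is Bernoulli of entropy $t$, which proves (2).
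\end{proof}

\vspace{-\baselineskip}
\renewcommand{\refname}{}
\end{document}
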